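\documentclass[a4paper,12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Inner Lipschitz regular normal threefolds are smooth]{Inner Lipschitz regular normal threefolds are smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mumford's theorem says that a topologically regular normal complex surface is smooth. We prove that a normal complex threefold, of any embedding dimension, is smooth if it is locally bi-Lipschitz homeomorphic to a ball for its inner metric. For a normal set of any dimension, the same hypothesis forces the singular locus to have codimension at least four. Without normality, it implies that the multiplicity divides $k^n$, where $n$ is the dimension and $k$ is the generic multiplicity of the tangent cone. The smoothness of Lipschitz regular analytic sets follows from the case $k=1$.
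\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Mumford \cite{M}, \emph{a point of a normal complex surface is smooth if its link is simply connected}. Topology alone gives no such criterion in dimension three: the link of $x^2+y^2+z^2+w^3=0$ is a sphere \cite{Br}. McLean \cite{Mc} obtained a criterion for threefolds from the contact structure of the link.

A metric criterion was found by Birbrair, Fernandes, L\^e and Sampaio \cite{BFLS}: \emph{a complex algebraic set which is subanalytically bi-Lipschitz homeomorphic to a ball is smooth}. Sampaio \cite{S1} removed the subanalyticity. The Lipschitz condition was later relaxed to H\"older conditions with exponents close to $1$ in \cite{S2,HNNV}, and to conditions of local contractibility or metric conicalness in \cite{FS1}. All these results concern the outer metric, that is, the distance of the ambient space.

Regularity for the outer metric amounts to two conditions: regularity for the inner (arc-length) metric, and normal embedding, which means that the two metrics are equivalent. In this paper we keep only the first. It does not imply smoothness by itself, since every irreducible curve germ satisfies it. We show that up to dimension three it is enough to add Mumford's own hypothesis (Theorem \ref{thm:normal}):

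\smallskip
\emph{If a normal complex analytic set is inner Lipschitz regular, then its singular locus has codimension at least four. In particular, an inner Lipschitz regular normal threefold is smooth.}
\smallskip

\noindent The embedding dimension is arbitrary. The singularities are not assumed to be isolated or Cohen--Macaulay, and the homeomorphism need not be subanalytic. Unlike a surface, an inner Lipschitz regular threefold can have a singular normalization (Example \ref{ex:brieskorn}).

For sets which need not be normal we prove the following in every dimension (Theorem \ref{thm:mult}):

\smallskip
\emph{The tangent cone of an inner Lipschitz regular germ of dimension $n$ is irreducible. If $k$ is its generic multiplicity, then the multiplicity of the germ divides $k^n$.}
\smallskip

\noindent The value $k^n$ is attained for all $k$ and $n$. Outer Lipschitz regularity forces $k=1$, so this contains the theorems of \cite{BFLS,S1}. We do not know whether inner Lipschitz regular normal sets of dimension at least four are always smooth. Remark \ref{rem:higher} describes an obstacle.

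The proofs have two main parts. The first is an algebraic model of the inner tangent cone of Bernig and Lytchak \cite{BL}; for surfaces, compare \cite[Section 9]{BNP}. It is a quasi-homogeneous variety, and the germ degenerates to it with no vanishing cycles. Degenerations of this kind were studied by Fern\'andez de Bobadilla and Koll\'ar \cite{FK}. The second part takes the place of Prill's theorem on cones \cite{P}, which fails for quasi-homogeneous varieties. It uses the relation between circle actions on $S^5$ and rational homology projective planes, as explained by Koll\'ar \cite{K}, together with the Riemann--Roch formula and the orbifold Bogomolov--Miyaoka--Yau inequality.

\section{The inner tangent cone}

Let $X\subset\C^N$ be a reduced complex analytic set of dimension $n\geq1$ at $0$. The \emph{inner metric} $d_X$ is the infimum of the lengths of paths in $X$. Its local bi-Lipschitz class does not depend on the embedding. The symbol $\diam$ refers to the Euclidean distance, and $\mu_q$ is the group of $q$-th roots of unity.

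\begin{definition}
We say that $X$ is \emph{inner Lipschitz regular} at $0$ if an open neighborhood of $0$, with the metric $d_X$, is bi-Lipschitz homeomorphic to an open Euclidean ball. We say that $X$ is \emph{stably regular} at $0$ if $X\times\C^e$ is inner Lipschitz regular at $0$ for some $e\geq0$.
\end{definition}

In this section $X$ is stably regular at $0$, and $D=2n+2e$. Since $X\times\C^e$ is a topological manifold near $0$, local homology shows that $X$ is irreducible at every point near $0$. So the normalization of a small representative of $X$ is a homeomorphism.

A compact subanalytic set is a finite union of compact normally embedded sets \cite{KO,BM}. Any two points of a connected subset are joined by a chain of boundedly many points of this subset, in which consecutive points belong to a common piece. Hence the inner diameter of a connected subset of $X\times\C^e$ near $0$ is at most a constant times its Euclidean diameter (see also \cite{S2}). Small balls of $X\times\C^e$ about $0$ are connected. We thus obtain a ball $B\subset\R^D$ centered at $0$, an open embedding $\psi\colon B\to X\times\C^e$ with $\psi(0)=0$, and a constant $L$ such that
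\begin{equation}\label{eq:psi}
\begin{gathered}
|\psi(u)-\psi(v)|\leq L|u-v|,\qquad |u|\leq L|\psi(u)|,\\
\diam A\leq L\diam\psi(A)\quad\text{for every connected }A\subset B.
\end{gathered}
\end{equation}

Take $X$ closed in the ball $|x|<\varepsilon$. For an integer $a\geq1$, let $\cX_a$ be the normalization of the closure of
$$\{(z,s)\in\C^N\times\C^*\ :\ s^az\in X\}$$
in the open set $|s^az|<\varepsilon$. The space $\cX_1$ is the normalized deformation of $X$ to its tangent cone $C_0X$, and $\cX_a$ is its normalized base change by $s\mapsto s^a$. From now on, $a$ is the least common multiple of the multiplicities of the components of $\{s=0\}$ in $\cX_1$. We put
$$\cX=\cX_a,\qquad Y=\{s=0\}\subset\cX.$$
By the choice of $a$, the function $s$ vanishes to order one along each component of $Y$. As $\cX$ is normal, $Y$ is reduced. The coordinates $z$ define a finite map $\varphi\colon Y\to|C_0X|$, and $\varphi_*[Y]$ is the fundamental cycle of $C_0X$. The degree of this cycle is the multiplicity $m$ of $X$ at $0$. Finally, the action $\lambda\cdot(z,s)=(\lambda^az,\lambda^{-1}s)$ of $\C^*$ lifts to $\cX$ and preserves $Y$.

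\begin{proposition}\label{prop:cone}
Let $X$ be stably regular at $0$.
\begin{enumerate}
\item The space $Y\times\C^e$ is homeomorphic to $\R^D$.
\item The Milnor fibre of $s\colon\cX\to\C$ at every point of $Y$ is contractible.
\item Let $V$ be a simply connected open subset of $Y$, or of a small neighborhood of $0$ in $X$. If $Z\subset V$ is a closed analytic subset of codimension at least two, then $V\setminus Z$ is connected and simply connected.
\item The set $\varphi^{-1}(0)$ is a single point $o$, the space $Y^*=Y\setminus\{o\}$ has the integral homology of $S^{2n-1}$, and $Y$ is irreducible, with effective $\C^*$-action. Moreover $a$ divides $\deg\varphi$, and $m$ divides $a^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $W=\cX\times\C^e$, let $W_s$ be the fibres of $s$, and let $\Phi\colon W\to\C^N\times\C^e$ be given by $z$ and the second projection. For $p\in W_0$, let $B_\delta(p)$ be a small ball in a local embedding of $W$. For $0<|s|\ll\delta$, the set $F_\delta(s)=W_s\cap B_\delta(p)$ is the Milnor fibre at $p$ \cite{Le}.

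This fibre is connected. Indeed, since $W$ is normal, the complement of $W_0$ in a Milnor tube is connected. If the fibre had $r>1$ components, the monodromy would permute them cyclically, and $s$ would have an $r$-th root on this complement. The root would extend across $W_0$ by normality, which is impossible because $W_0$ is reduced.

(1) For $s>0$, the map $\Phi$ is a homeomorphism from $W_s$ onto $s^{-a}(X\times\C^e)$. Define $\psi_s\colon s^{-a}B\to W_s$ by
$$\Phi\psi_s(u)=s^{-a}\psi(s^au).$$
The maps $\Phi\psi_s$ satisfy \eqref{eq:psi} with the same $L$. The map $(\Phi,s)$ is finite. So, within a compact part of $W$, a connected set whose image is small must itself be small: otherwise a Hausdorff limit of such sets would be a nontrivial continuum in a fibre. It follows that the maps $\psi_s$ are locally bounded and equicontinuous as $s\to0$. Choose $s_j\to0$ such that $\psi_{s_j}$ converges locally uniformly to a map $\psi_0\colon\R^D\to W_0$. The second inequality in \eqref{eq:psi} shows that $\psi_0$ is proper, and it also gives the following.

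\smallskip
$(*)$ If points $p_j\in W_{s_j}$ converge to $p$, possibly along a subsequence, then $p_j=\psi_{s_j}(u_j)$ for large $j$, the $u_j$ are bounded, and $\psi_0$ sends their accumulation points to $p$.
\smallskip

Every $p\in W_0$ is such a limit, so $\psi_0$ is surjective. Suppose that $\psi_0(u)=\psi_0(v)=p$. For large $j$, the connected set $F_\delta(s_j)$ lies in the image of $\psi_{s_j}$, and it contains $\psi_{s_j}(u)$ and $\psi_{s_j}(v)$. By \eqref{eq:psi}, $|u-v|\leq L\diam\Phi(B_\delta(p))$. Letting $\delta\to0$, we get $u=v$. Thus $\psi_0$ is a homeomorphism.

(2) Given $p$ and a small $\delta$, take a closed ball $K$ centered at $\psi_0^{-1}(p)$ with $\psi_0(K)\subset B_\delta(p)$. By $(*)$ and the injectivity of $\psi_0$, there is $\delta'<\delta$ such that
$$F_{\delta'}(s_j)\subset\psi_{s_j}(K)\subset F_\delta(s_j)$$
for all large $j$. For large $j$, the inclusion $F_{\delta'}(s_j)\subset F_\delta(s_j)$ is a homotopy equivalence. It factors through a ball, so the Milnor fibre is contractible. The factor $\C^e$ does not change its homotopy type.

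(3) Passing to the limit in \eqref{eq:psi}, we have $\diam A\leq L\diam\Phi\psi_0(A)$ for every compact connected $A\subset\R^D$. Apply this to the preimages of segments in coordinate charts of the strata of $Z\times\C^e$. It shows that $\psi_0^{-1}$ is locally Lipschitz on each stratum. Therefore $\psi_0^{-1}(Z\times\C^e)$ has Hausdorff dimension at most $D-4$. Almost every translate of a piecewise linear path or disc in $\R^D$ misses such a set. This proves the assertion for $Y$. For $X$, use $\psi$ instead of $\psi_0$.

(4) Sending $y$ to $\lim_{\lambda\to0}\lambda\cdot y$ retracts the connected space $Y$ onto the finite set $\varphi^{-1}(0)$, so this set is a point $o$. By (1) and the K\"unneth formula, $Y$ has the local homology of $\R^{2n}$ at $o$. Hence $Y^*$ has the homology of $S^{2n-1}$, and $Y$ is irreducible at $o$. All components of $Y$ contain $o$, so $Y$ is irreducible.

Consequently the special fibre of $\cX_1=\cX/\mu_a$ is irreducible of multiplicity $a$, and $\cX\to\cX_1$ is unramified at a general point of $Y$. So $\mu_a$ acts freely on a dense open subset of $Y$. Since $\varphi$ is $\mu_a$-invariant, $a$ divides $\deg\varphi$. All stabilizers of points of $Y^*$ lie in $\mu_a$, so the action of $\C^*$ is effective.

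The last assertion is an equivariant form of Prill's argument \cite{P}. Composing $\varphi$ with a general linear projection gives a finite map $\pi\colon Y\to\C^n$ of degree $m$. It is equivariant when $\C^*$ acts on $\C^n$ with weight $a$. Consider the Borel fibrations of the $S^1$-spaces $Y^*$ and $\C^n\setminus\{0\}$ over $\C\PP^\infty$, whose cohomology ring is $\Z[\xi]$. A generator of $H^{2n-1}(Y^*,\Z)$ transgresses to $c\,\xi^n$ for some $c\in\Z$. A generator of $H^{2n-1}(\C^n\setminus\{0\},\Z)$ transgresses to the Euler class $\pm a^n\xi^n$, and $\pi^*$ sends it to $\pm m$ times the first generator. By naturality, $mc=\pm a^n$.
\end{proof}

\section{Quasi-homogeneous threefolds}

We need the following facts about a projective surface $E$ with quotient singularities and a Weil divisor $\Gamma$ on $E$.

\begin{itemize}
\item Serre duality holds for $\cO_E(\Gamma)$. If $\Gamma-K_E$ is ample, then $H^i(E,\Gamma)=0$ for $i>0$, by the Kawamata--Viehweg theorem.
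\item The difference $\chi(\Gamma)-\chi(\cO_E)-\frac12\Gamma\cdot(\Gamma-K_E)$ is a sum of terms which depend only on the local classes of $\Gamma$ at the singular points, and which vanish where $\Gamma$ is Cartier \cite{Bl}.
\item If $K_E$ is ample and the local groups have orders $\nu_j$, then
$$K_E^2\leq3e_{\rm orb},\qquad e_{\rm orb}=e(E)-\sum_j(1-1/\nu_j),$$
where $e(E)$ is the topological Euler characteristic; see \cite[Theorem 1]{K}. If moreover $E$ is smooth and equality holds, then $E$ is covered by the ball \cite{Yau}.
\end{itemize}

In the next proposition, sheaf cohomology is algebraic and a subscript denotes a weight space.

\begin{proposition}\label{prop:graded}
Let $R=\bigoplus_{j\geq0}R_j$, with $R_0=\C$, be the coordinate ring of a normal affine threefold with an effective $\C^*$-action. Suppose that the complement $Y^*$ of the vertex is smooth and simply connected, with the integral homology of $S^5$. Let $a\geq1$ be such that the elements of $R_a$ have no common zero in $Y^*$. Assume that
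\begin{equation}\label{eq:gap}
\text{if }0<j<a\text{ and }H^1(Y^*,\cO)_i=0\text{ for all }i>j,\text{ then }R_j=0.
\end{equation}
Then $a=1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the stabilizers.} All stabilizers in $Y^*$ are contained in $\mu_a$. For a power $q>1$ of a prime $p$, let $F_q\subset Y^*$ be the fixed set of $\mu_q$. By Smith's theorem \cite[Chapter III]{Bre}, the closed manifold $F_q/\R_{>0}$ is empty or has the $\Z/p$-homology of a sphere. So $F_q$ is empty, a single orbit, or a connected smooth surface whose quotient by $\C^*$ is a rational curve.

Let $G_1,\dots,G_r\subset Y^*$ be the irreducible surfaces with nontrivial generic stabilizers $\mu_{q_1},\dots,\mu_{q_r}$. We have $G_i=F_p$ for each prime $p$ dividing $q_i$. Hence the $q_i$ are pairwise coprime. Put
$$Q=q_1\cdots q_r,\qquad b=a/Q\in\Z.$$
The stabilizer of $y\in Y^*$ in $\mu_Q$ is the product of those $\mu_{q_i}$ for which $y\in G_i$. In coordinates which diagonalize the stabilizer of $y$, these $G_i$ are distinct coordinate hyperplanes containing the direction of the orbit. In particular, at most two of them pass through $y$. It follows that $Y'=Y^*/\mu_Q$ and the images of the $G_i$ in $Y'$ are smooth. The manifold $Y'$ has the rational homology of $S^5$. It is simply connected, because $\mu_Q$ is generated by elements with fixed points \cite{Arm}.

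Suppose that a prime $p$ divides the order of the stabilizer of the image of $y$ in the group $\C^*/\mu_Q$. Then $y\in F_q$, where $q$ is the least power of $p$ not dividing $Q$. This $F_q$ is not a surface, so it is a single orbit. Thus $\C^*/\mu_Q$ has finitely many nonfree orbits in $Y'$, and the orders $\nu_1,\dots,\nu_t$ of their stabilizers are pairwise coprime. The product $\nu=\nu_1\cdots\nu_t$ divides $b$.

\smallskip
\emph{Step 2: the quotient surface.} The surface $E=\operatorname{Proj}R$ is the quotient of $Y'$ by $\C^*/\mu_Q$. Its singular points $P_1,\dots,P_t$ are cyclic quotient singularities of orders $\nu_1,\dots,\nu_t$. By the Gysin sequence, $E$ has the Betti numbers of $\PP^2$. Therefore $H^1(E,\cO)=H^2(E,\cO)=0$. The direct image of $\cO_{Y'}$ is $\bigoplus_{l\in\Z}\cO_E(lH)$ for an ample Weil divisor $H$ which generates all the local class groups. We have $H^0(E,lH)=R_{lQ}$, and $bH$ is Cartier and base point free.

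Over the smooth part $E^0$ of $E$, the map $Y'\to E$ is a principal $\C^*$-bundle. Its total space is the complement of finitely many orbits in $Y'$, so it is simply connected and has $H^2(\,\cdot\,,\Z)=0$. Hence $\pi_1(E^0)=1$ and $H^2(E^0,\Z)=\Z H$. A numerically trivial Weil divisor class is torsion, since $H^1(E,\cO)=0$, and is then trivial, since $\pi_1(E^0)=1$. So
$$\operatorname{Cl}(E)=\Z H,\qquad H^2(E,\Z)=\operatorname{Pic}(E)=\Z\,\nu H.$$
Lefschetz duality identifies $H_2(E,\Z)$ with $H^2(E^0,\Z)$, and its pairing with $H^2(E,\Z)$ is perfect. This gives $H\cdot H=1/\nu$.

Write $K_E\sim\kappa H$. Then $\kappa\neq0$, as $H^0(E,K_E)=0$. Vanishing, duality and $H^1(E,\cO)=0$ give
\begin{equation}\label{eq:van}
H^1(E,lH)=0\quad\text{unless }0<l<\kappa.
\end{equation}
In particular $\chi(-H)\geq0$. Since $bH$ is Cartier, the local terms of Riemann--Roch for $(b-1)H$ and $-H$ agree, and
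$$\chi((b-1)H)=\chi(-H)+\frac{b(b-\kappa-2)}{2\nu}.$$
The group $H^2(E,(b-1)H)$ vanishes when $b-1>\kappa$. We conclude that
\begin{equation}\label{eq:rr}
b>\kappa+2\quad\Longrightarrow\quad R_{(b-1)Q}=H^0(E,(b-1)H)\neq0.
\end{equation}

\smallskip
\emph{Step 3: the weights of $H^1(Y^*,\cO)$.} Let $D_i\sim d_iH$ be the rational curve $G_i/\C^*$, and put $d=d_1+\dots+d_r$. An equation of $D_i$ is an element of $R_{d_iQ}$ with divisor $q_iG_i$. Since $Y^*$ is simply connected, this element has a holomorphic $q_i$-th root $y_i$. The root is homogeneous of weight $d_iQ/q_i$, so it belongs to $R$. It is an equation of $G_i$, so $\mu_{q_i}$ acts on it by a faithful character. Thus $\gcd(d_i,q_i)=1$.

The monomials $y_1^{\alpha_1}\cdots y_r^{\alpha_r}$ with $0\leq\alpha_i<q_i$ realize each character of $\mu_Q$ once. A local eigenfunction is divisible by the monomial with the same character, as one sees from its order along each $G_i$. So these monomials are a basis of $\cO_{Y^*}$ over $\cO_{Y'}$, and
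$$H^1(Y^*,\cO)=\bigoplus_{\alpha,\,l}y^\alpha\,H^1(E,lH).$$
By \eqref{eq:van}, this group is zero if $\kappa<0$. If $\kappa>0$, its weights are at most $Q(\kappa-1+d)$.

\smallskip
\emph{Step 4: the case $\kappa<0$.} Here \eqref{eq:gap} says that $R_j=0$ for all $0<j<a$. If $b\geq2$, this contradicts \eqref{eq:rr}. So $b=\nu=1$, and $H$ is ample and base point free with $H\cdot H=1$. Therefore $E=\PP^2$. If $r>0$, then $D_1$ is a smooth rational plane curve, so $d_1\leq2$. As $q_1\geq2$ is prime to $d_1$, we get $d_1<q_1$. Then $y_1$ has weight less than $Q=a$, a contradiction. Hence $r=0$ and $a=1$.

\smallskip
\emph{Step 5: the case $\kappa>0$ does not occur.} By Step 3, \eqref{eq:gap} and \eqref{eq:rr},
\begin{equation}\label{eq:alt}
b\leq\kappa+2\quad\text{or}\quad b<\kappa+d.
\end{equation}
The Bogomolov--Miyaoka--Yau inequality reads
\begin{equation}\label{eq:bmy}
\kappa^2\leq3\nu\,e_{\rm orb}\leq9\nu,\qquad e_{\rm orb}=3-\sum_{j=1}^t(1-1/\nu_j).
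\end{equation}
In particular $e_{\rm orb}>0$. The $\nu_j$ are pairwise coprime and $\frac12+\frac13+\frac15+\frac17+\frac1{11}<2$, so $t\leq4$.

Suppose that $r>0$. The curve $D_i$ is rational, and it is smooth in the orbifold charts of $E$. Orbifold adjunction gives
$$0<\frac{d_i(\kappa+d_i)}{\nu}=-2+\sum_{P_j\in D_i}(1-1/\nu_j)\leq1-e_{\rm orb}<1.$$
Thus every $D_i$ contains at least three singular points, and $\nu\geq30$. Each point lies on at most two of the $D_i$, so $3r\leq2t\leq8$ and $r\leq2$. If $d_1$ is the largest of the $d_i$, then
$$\kappa+d\leq\kappa+2d_1\leq d_1(\kappa+d_1)+1\leq\nu\leq b.$$
Also $\kappa+2\leq3\sqrt\nu+2<\nu\leq b$. This contradicts \eqref{eq:alt}.

So $r=0$, and $b\leq\kappa+2$. Since $bH$ is ample and base point free, $h^0(bH)\geq3$. In particular $b\neq\kappa$. If $b<\kappa$, then $\kappa\geq\nu+1$. If $b>\kappa$, then
$$3\leq h^0(bH)=1+\frac{b(b-\kappa)}{2\nu}\leq1+\frac b\nu,$$
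so $\kappa\geq b-2\geq2\nu-2$. In both cases $\kappa\geq\nu+1$ whenever $\nu\geq3$, and \eqref{eq:bmy} gives $\nu\leq6$.

If $t\geq2$, the orders must be $2$ and $3$, and \eqref{eq:bmy} gives $49\leq\kappa^2\leq33$, which is absurd. So $t\leq1$, and \eqref{eq:bmy} becomes
$$\kappa^2\leq6\nu+3.$$
This excludes $\nu=5$ and $\nu=6$. For the remaining values we use Noether's formula $K^2=10-b_2$ on the minimal resolution of $E$.
\begin{itemize}
\item If $\nu=1$, then $K_E^2=9=3e(E)$. So $E$ is covered by the ball, although it is simply connected.
\item If the singular point has type $\frac1\nu(1,1)$, then $K_E^2=8+(\nu-2)^2/\nu$. So $\kappa^2=(\nu+2)^2>6\nu+3$.
\item Otherwise the singular point is $A_2$ or $A_3$, and $K_E^2=10-\nu$. So $\kappa^2$ equals $21$ or $24$, and neither is a square.
\end{itemize}
Each case is impossible.
\end{proof}

\section{Main results}

\begin{theorem}\label{thm:mult}
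Let $X\subset\C^N$ be a complex analytic set which has dimension $n$ and is inner Lipschitz regular at $0$. Then $|C_0X|$ is irreducible. If $k$ is the multiplicity of the scheme $C_0X$ along $|C_0X|$, then the multiplicity of $X$ at $0$ divides $k^n$. In particular, $0$ is a smooth point if and only if $C_0X$ is generically reduced.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:cone}(4), the cone $|C_0X|=\varphi(Y)$ is irreducible, and $k=\deg\varphi$. Moreover $a$ divides $k$ and $m$ divides $a^n$. A point of multiplicity one is smooth.
\end{proof}

If the chart $\psi$ is bi-Lipschitz for the outer metric, then so is the limit $\varphi\psi_0$. Then $\varphi$ is injective and $k=1$, which recovers \cite{BFLS,S1}. The fact that normal embedding implies $k=1$ is in \cite{FS2}.

The theorem is sharp. Let $X$ be the image of $\C^n$ under all the monomials of degrees $k$ and $k+1$. This map is injective, and near $0$ it induces a length element comparable to $|x|^{k-1}|dx|$. Hence $x\mapsto|x|^{k-1}x$ is an inner bi-Lipschitz chart. The tangent cone has generic multiplicity $k$, and $X$ has multiplicity $k^n$.

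\begin{theorem}\label{thm:normal}
Let $X$ be a normal complex analytic set which is inner Lipschitz regular at $0$. Then, near $0$, the singular locus of $X$ has codimension at least four. In particular, if $\dim X\leq3$, then $0$ is a smooth point of $X$.
\end{theorem}

\begin{proof}
Suppose that $\Sing X$ has a component $Z$ of codimension $c\leq3$ through $0$. By normality, $c\geq2$. Choose a linear projection $\rho$ to $\C^{\dim Z}$ which is generically finite on $Z$, and a general point $x\in Z$ near $0$. By the Bertini theorem for normal spaces \cite{Ma}, the germ at $x$ of the fibre $X'$ of $\rho|_X$ is normal of dimension $c$, and it is smooth outside $x$. It is singular at $x$, since otherwise $X$ would be smooth there. By Mostowski's theorem on Lipschitz triviality along the strata of a suitable stratification \cite{Mo,Par}, the germ $(X,x)$ is bi-Lipschitz homeomorphic to $(X',x)\times(\C^{\dim Z},0)$. Such a homeomorphism is also bi-Lipschitz for the inner metrics, so $X'$ is stably regular at $x$.

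It is therefore enough to prove that a stably regular normal germ $(X,0)$ of dimension two or three, which is smooth outside $0$, is smooth. In dimension two the link is simply connected by Proposition \ref{prop:cone}(3), and Mumford's theorem applies.

Let $\dim X=3$. Isolated singularities are algebraic \cite[Theorem 3.8]{Ar}, so we may take for $X$ a normal affine variety which is smooth outside $0$. We perform the construction of $\cX$ algebraically, which does not change a neighborhood of $Y$. The next two lemmas verify the hypotheses of Proposition \ref{prop:graded}.

\begin{lemma}\label{lem:smooth}
The variety $Y^*$ is smooth.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:smooth}]
Suppose first that $\Sing Y$ has a component of dimension two. Cut $\cX$ by two general hyperplanes in an affine embedding, and let $y$ be a point where the section meets this component. The section is a normal surface, on which $s$ defines a smoothing of a reduced curve singular at $y$. The first Betti number of its Milnor fibre is the Milnor number of the curve, and this is positive \cite{BG}. The section is transverse to a Whitney stratification of $(\cX,Y)$, and nearby cycles commute with restriction to such sections \cite[Section 4.3]{Sch}. So the Milnor fibre of $s\colon\cX\to\C$ at $y$ has the same cohomology. This contradicts Proposition \ref{prop:cone}(2). Hence $\dim\Sing Y\leq1$.

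Now let $y\in Y^*$. Using the action, we may assume that $z_i(y)=1$ for some $i$. Put $T=\{z_i=1\}\subset\cX$ and $S=T\cap Y$. The action map $\C^*\times T\to\{z_i\neq0\}$ is an unramified covering. So, near $y$, the pair $(\cX,Y)$ is the product of $(T,S)$ with a disc. Thus $T$ is a normal threefold, and $S$ is a reduced Cartier divisor which is smooth in a punctured neighborhood of $y$. The threefold $T$ is smooth at the smooth points of $S$. It is also smooth outside $S$, because $X\setminus\{0\}$ is smooth. By Proposition \ref{prop:cone}(3), the link of $S$ at $y$ is connected and simply connected. By Mumford's theorem, the normalization $\overline S$ of $(S,y)$ is smooth.

It remains to show that $S=\overline S$. Replace $T$ and $S$ by the spectra of their local rings at $y$, and let $T^*$ and $S^*$ be the punctured spectra. Take a resolution $\widetilde T\to T$ which is an isomorphism over $T^*$ and for which the strict transform $\widetilde S$ of $S$ is smooth. Let $F$ be the fibre over $y$. The Grauert--Riemenschneider theorem and duality give $H^2_F(\widetilde T,\cO)=0$; see \cite{HO}. So the restriction
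$$H^1(\widetilde T,\cO)\longrightarrow H^1(T^*,\cO)$$
is surjective, and $H^1(T^*,\cO)$ is a finitely generated module. The map $H^1(\widetilde T,\cO)\to H^1(S^*,\cO)$ factors through $H^1(\widetilde S,\cO)$, which vanishes because $\overline S$ is smooth. Therefore the last arrow of the exact sequence
\begin{multline*}
H^0(T^*,\cO)\to H^0(S^*,\cO)\to H^1(T^*,\cO)\\
\xrightarrow{\ s\ }H^1(T^*,\cO)\to H^1(S^*,\cO)
\end{multline*}
is zero. By Nakayama's lemma, $H^1(T^*,\cO)=0$. So $\cO(T)=H^0(T^*,\cO)$ maps onto $H^0(S^*,\cO)=\cO(\overline S)$. This means that $S=\overline S$, and $Y$ is smooth at $y$.
\end{proof}

The variety $Y$ might still fail to be normal at $o$. Let $R=H^0(Y^*,\cO)$ be the coordinate ring of its normalization.

\begin{lemma}\label{lem:lift}
The ring $R$ satisfies condition \eqref{eq:gap}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:lift}]
Let $A$ be the coordinate ring of $\cX$, graded so that $s$ has weight $-1$ and the $z_i$ have weight $a$. Since $X$ is normal, $A\subset\cO(X)[s,s^{-1}]$. Thus $A_j=s^{-j}I_j$ for a decreasing sequence of ideals $I_j\subset\cO(X)$. The ideal $I_a$ contains the coordinates $s^az_i$ of $X$, which generate the maximal ideal of $0$. The ideal $I_1$ is proper, because $s$ is not a unit. So $I_1=\dots=I_a$, that is,
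\begin{equation}\label{eq:A}
A_j=sA_{j+1}\quad\text{for }0<j<a.
\end{equation}

Let $U=\{z\neq0\}\subset\cX$, so that $U\cap Y=Y^*$. By normality, $H^0(U,\cO)=A$. We have exact sequences
$$A_j\to R_j\to H^1(U,\cO)_{j+1},$$
$$H^1(U,\cO)_{i+1}\xrightarrow{\ s\ }H^1(U,\cO)_i\to H^1(Y^*,\cO)_i.$$
The module $\bigoplus_{j\geq0}A_j$ is finite over $\cO(X)[z_1,\dots,z_N]$, and it has the same localizations at the $z_i$ as $A$. Serre's vanishing theorem therefore gives $H^1(U,\cO)_i=0$ for all large $i$.

Suppose that $0<j<a$ and that $H^1(Y^*,\cO)_i=0$ for all $i>j$. Descending induction with the second sequence gives $H^1(U,\cO)_{j+1}=0$. So $A_j\to R_j$ is surjective. This map is zero by \eqref{eq:A}, whence $R_j=0$.
\end{proof}

We now finish the proof of the theorem. By Proposition \ref{prop:cone}, the action on $Y$ is effective, and $Y^*$ is simply connected with the homology of $S^5$. The functions $z_i\in R_a$ have no common zero in $Y^*$. By the two lemmas, Proposition \ref{prop:graded} applies and gives $a=1$. Since $m$ divides $a^3$, the germ $(X,0)$ has multiplicity one and is smooth.
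\end{proof}

A germ is \emph{inner metrically conical} if it is inner bi-Lipschitz homeomorphic to the straight cone over its link. The following is an inner version, for threefolds, of a theorem of Fernandes and Sampaio \cite{FS1}.

\begin{corollary}
A normal isolated threefold singularity whose link is a homotopy sphere is not inner metrically conical.
\end{corollary}

\begin{proof}
A smooth homotopy $5$-sphere is diffeomorphic to $S^5$. So the cone over the link is inner Lipschitz regular, and Theorem \ref{thm:normal} applies.
\end{proof}

By Proposition \ref{prop:cone}(3) and Mumford's theorem, the normalization of an inner Lipschitz regular surface is smooth. This is false for threefolds.

\begin{example}\label{ex:brieskorn}
Let $(a_1,a_2,a_3,a_4)=(2,2,2,3)$ and $V=\{\sum y_i^{a_i}=0\}\subset\C^4$. Let $X\subset\C^8$ be the image of $V$ under the finite injective map
$$y\longmapsto(y_i^{a_i},\,y_i^{a_i+1})_{1\leq i\leq4}.$$
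The singular threefold $V$ is the normalization of $X$. Near $0$, lengths in $X$ are comparable to the lengths pulled back by the branched covering $u_i=y_i^{a_i}$ from $V$ to the hyperplane $\Pi=\{\sum u_i=0\}$. This is a polyhedral K\"ahler metric, of the kind studied in \cite{Pa}.

Subdivide $\Pi$ into real simplicial cones, compatibly with the subspaces $u_i=0$, and lift the subdivision to $V$. Then $V$, with the pulled back metric, becomes the cone over a finite polyhedron. This polyhedron is semialgebraically homeomorphic to the link of $V$, which is diffeomorphic to $S^5$ \cite{Br}. By the uniqueness of semialgebraic triangulations \cite{SY}, it is a piecewise linear sphere. Piecewise linear homeomorphisms of compact polyhedra are bi-Lipschitz for the length metrics. So $X$ is inner Lipschitz regular at $0$.
\end{example}

\begin{remark}\label{rem:higher}
Let $E$ be a projective manifold homotopy equivalent to $\C\PP^{n-1}$, where $n\geq3$, and let $H$ be the ample generator of its Picard group. Suppose that $aH$ is very ample for some $a\geq2$, while $H^0(E,jH)=0$ for $0<j<a$. The normal variety $\operatorname{Spec}\bigoplus_jH^0(E,jH)$ then has multiplicity $a^n$ at its vertex. The generators of weight greater than $a$ do not affect the bi-Lipschitz class of the inner metric. So this metric is that of a cone over a smooth homotopy sphere, and the vertex is inner Lipschitz regular.

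A proof that inner Lipschitz regular normal sets are smooth in all dimensions would thus have to exclude every such $E$. For $\dim E\leq6$ one knows that $E\cong\C\PP^{n-1}$ \cite{LW}. We know of no argument which excludes them in general.
\end{remark}

\end{document}
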